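\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}

\title{Grid-free Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the conjectures of Bukh and Jiang on hypersurfaces in $\C^s\times\C^s$ that contain no product $S\times T$ with $|S|=s$ and $|T|=t$. They predicted that such a hypersurface is equivalent to one of bounded degree, and proposed three notions of equivalence. We show that all three versions are false, and we prove a version that is true: the hypersurface is pulled back from the incidence relation between hyperplanes and the points of a variety of degree less than $t$.

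We also treat finite fields, where these hypersurfaces give the known extremal $K_{s,t}$-free graphs. For $s\geq 4$, a $K_{s,s}$-free graph on $O(q^s)$ vertices that is defined with bounded complexity over a field $\F_q$ of large characteristic has $O(q^{2s-2})$ edges. This is sharp, and it misses the K\H{o}v\'ari-S\'os-Tur\'an bound by a factor $q$. Finally, we show that the projective norm graph contains $K_{s,(s-1)!}$ for all large $q$, which answers a question of Bayer, M\'esz\'aros, R\'onyai, and Szab\'o.
\end{abstract}

\section{Introduction}
\label{sec:intro}

By the theorem of K\H{o}v\'ari, S\'os, and Tur\'an \cite{KST}, a graph with $n$ vertices and no $K_{s,t}$ has\footnote{Subscripts in the $O$-notation list the parameters on which the implied constant may depend.} $O_{s,t}(n^{2-1/s})$ edges. This bound is attained for $s=t=2$ \cite{ERS}, for $s=t=3$ \cite{Br}, and when $t$ is much larger than $s$ \cite{KRS,ARS,B2}. These constructions have a common shape. The vertices are the $\F_q$-points of two varieties of dimension $s$, and the edges are the $\F_q$-points of a hypersurface in their product. Bukh and Jiang \cite{BJ} asked which hypersurfaces can be used in this way. They set finite fields aside as too difficult, and made precise conjectures over $\C$.

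\begin{definition}
An \emph{$(s,t)$-grid} is a product $S\times T$ with $|S|=s$ and $|T|=t$, and a set that contains no such product is \emph{$(s,t)$-grid-free}. A hypersurface $H\subset\C^s\times\C^s$ is \emph{almost $(s,t)$-grid-free} if $H\cap(U\times V)$ is $(s,t)$-grid-free for some nonempty Zariski open sets $U,V\subset\C^s$.
\end{definition}

We write $x$ and $y$ for the coordinates on the two factors. The informal conjecture of \cite{BJ} is that an almost $(s,t)$-grid-free hypersurface is equivalent, in some suitable sense, to one whose degree in $y$ is $O_{s,t}(1)$. It is made precise in \cite[Section 2]{BJ} in three ways,\footnote{The first two are stated in $\PP^s\times\PP^s$. For our purposes nothing is lost by passing to affine charts.} which differ in the change of coordinates $\sigma$ that may be applied to $y$.
\begin{itemize}
\item The \emph{birational conjecture} allows any birational map $\sigma$, and asks for agreement with a hypersurface of bounded degree on some product of nonempty open sets.
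\item The \emph{biregular conjecture} asks for agreement on the given set $U\times V$, with $\sigma$ an isomorphism from $V$ to a subset of $\PP^s$.
\item The \emph{affine conjecture} is the case $U=V=\C^s$, with $\sigma$ required to be a polynomial automorphism.
\end{itemize}
Bukh and Jiang proved these for $s=1$, and proved the biregular conjecture for $s=t=2$ when $V$ is the whole projective plane.

Our first theorem proves the informal conjecture, with a different notion of equivalence. From now on $s\geq2$. Call a nonconstant polynomial $F(x,y)$ \emph{reduced} if it is squarefree and has no nonconstant factor in $\C[x]$ or $\C[y]$. Such factors disappear when we shrink $U$ and $V$, so it is enough to consider zero sets $Z(F)$ of reduced polynomials. Write
\begin{equation}\label{eq:rank}
F(x,y)=g_0(x)f_0(y)+\cdots+g_N(x)f_N(y)
\end{equation}
with $N$ minimal. Let $\varphi_F=(f_0:\cdots:f_N)$, and let $Y_F\subset\PP^N$ be the closure of the image of this rational map.

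\begin{theorem}\label{thm:structure}
Let $F$ be reduced, and suppose that $Z(F)\subset\C^s\times\C^s$ is almost $(s,t)$-grid-free. Then $Y_F$ has dimension $s$, and
\[\deg\varphi_F\cdot\deg Y_F\leq t-1,\]
where $\deg\varphi_F$ is the size of a general fiber. In particular, \eqref{eq:rank} has at most $s+t-1$ terms.
\end{theorem}

Thus the equation becomes linear in a point $\varphi_F(y)$ that runs over a variety of bounded degree. The three conjectures ask in addition for good coordinates on $\C^s$ itself, and our second theorem shows that these need not exist.

\begin{theorem}\label{thm:conj}
\leavevmode
\begin{enumerate}
\item[(a)] The birational conjecture is true for $t\leq s$.
\item[(b)] For every $s\geq2$, all three conjectures are false when $t$ is large enough. For $s=2$ they are false whenever $t\geq3$.
\item[(c)] The biregular and affine conjectures are false for $s=t=2$.
\item[(d)] For $s\geq4$ and $t$ large enough, the birational conjecture is false even among polynomials with $\deg\varphi_F=1$.
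\end{enumerate}
\end{theorem}

Our third theorem returns to finite fields, and to the case $s=t\geq4$, in which the tightness of the K\H{o}v\'ari-S\'os-Tur\'an bound is a long-standing problem. A subset of $\F_q^r$ has \emph{complexity at most $M$} if it is defined by a first-order formula of length at most $M$ in the language of rings, with arbitrary parameters from $\F_q$. This allows polynomial equations of bounded degree, and also conditions such as being a square.

\begin{theorem}\label{thm:finite}
For all $s\geq4$ and $M\geq 1$ there is a constant $C$ with the following property. Let $\F_q$ have characteristic at least $C$, and let $P$, $Q$, and $E\subset P\times Q$ have complexity at most $M$, with $|P|,|Q|\leq Mq^s$. Then
\[|E|\leq Cq^{2s-2},\]
unless $E$ contains an $(s,s)$-grid.
\end{theorem}

In particular, no hypersurface of bounded degree gives an extremal $K_{4,4}$-free graph in large characteristic, if the K\H{o}v\'ari-S\'os-Tur\'an bound is the truth. The closest earlier result is due to Blagojevi\'c, Bukh, and Karasev \cite{BBK}. They found grids in real hypersurfaces by topological methods, and deduced that the constructions for $K_{2,2}$ and $K_{3,3}$ have no direct analogue for $s\geq4$. That obstruction concerns a fixed equation in characteristic zero. It does not apply to equations that change with $q$ and avoid grids for arithmetic reasons. For instance, the norm graph of \cite{KRS} with $s=4$ has no $K_{4,25}$. Over the algebraic closure its equation becomes $\prod(x_i+y_i)=1$, which holds on the product of the curves $(\lambda,\lambda^{-1},0,0)$ and $(0,0,\mu,\mu^{-1})$.

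A related result is the two-dimensional Nullstellensatz of Nassajian Mojarrad, Pham, Valculescu, and de Zeeuw \cite[Theorem 2.5]{MPVZ}. It says that a polynomial of degree $d$ on $\C^2\times\C^2$ vanishes on a $(d^2+1,d^2+1)$-grid only if it is \emph{Cartesian}, meaning that it vanishes on a product of two curves. Their proof views $Z(F)$ as two mutually dual families of curves, and uses that the members of a family have either few common points or a common component. We use a similar duality and a similar dichotomy to bound the number of common points from \emph{below}. The dual family keeps the points counted by B\'ezout's theorem from merging or escaping to the boundary, and it also controls how the Galois group permutes them.

\paragraph{Constructions.}
The simplest counterexamples in Theorem \ref{thm:conj} are the hypersurfaces
\[y_2^2=y_1^n+x_1y_1+x_2.\]
Two distinct values of $x$ leave at most one value for $y_1$, so there is no $(2,3)$-grid. But the genus of the curve in $y$ grows with $n$, and no birational map can reduce it.

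Theorem \ref{thm:finite} is sharp, by the random algebraic method of Bukh \cite{B1}. Let $E\subset\F_q^s\times\F_q^s$ be the common zero set of two random polynomials of degree at most $s-1$ in $x$ and in $y$. Their values on an $(s,s)$-grid are independent and uniform, so the expected number of such grids in $E$ is at most one. The size of $E$ has mean $q^{2s-2}$ and variance at most $q^{2s-2}$. Hence some choice gives at least $q^{2s-2}/2$ points and at most two grids, and we delete a point from each grid.

\paragraph{Outline.}
Section \ref{sec:dual} contains the proof of Theorem \ref{thm:structure}, and Section \ref{sec:conj} that of Theorem \ref{thm:conj}. Section \ref{sec:rational} develops tools for finding grids over fields that are not algebraically closed, which we use in Section \ref{sec:finite} to prove Theorem \ref{thm:finite}. In Section \ref{sec:norm} we determine the largest $K_{s,t}$ in the projective norm graphs, and we give the background for that problem there. Section \ref{sec:discussion} lists some open questions.

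\section{B\'ezout's theorem for dual families}
\label{sec:dual}

Since $N$ is minimal in \eqref{eq:rank}, the $f_i$ are linearly independent, and so are the $g_i$. For $x\in\C^s$ we set
\[\Pi_x=\{z\in\PP^N: g_0(x)z_0+\cdots+g_N(x)z_N=0\}.\]
Wherever $\varphi_F$ is defined, we have $F(x,y)=0$ if and only if $\varphi_F(y)\in\Pi_x$. The $\Pi_x$ may form a very small family of hyperplanes, but duality shows that they cut dimensions as general hyperplanes do.\footnote{A statement holds for a \emph{general} point if it holds on a dense Zariski open set.}

\begin{lemma}\label{lem:proper}
Let $Z\subset\PP^N$ be a variety of dimension at most $s$. For general $x_1,\ldots,x_s\in\C^s$, the set $Z\cap\Pi_{x_1}\cap\cdots\cap\Pi_{x_s}$ is finite, and it is empty if $\dim Z<s$.
\end{lemma}
\begin{proof}
For every $z\in\PP^N$, the dual set $\{x:z\in\Pi_x\}$ is the zero set of the nonzero polynomial $\sum z_ig_i$. So the tuples $(z,x_1,\ldots,x_s)$ with $z\in Z\cap\bigcap\Pi_{x_i}$ form a variety of dimension at most $\dim Z+s(s-1)$. Now project this variety to $(\C^s)^s$.
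\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $Z(F)\cap(U\times V)$ be $(s,t)$-grid-free. Because $F$ is reduced, it is squarefree in $\C(y)[x]$, and each component of $Z(F)$ dominates both factors. We can therefore shrink $V$ so that, for every $y\in V$, the polynomial $F(\cdot,y)$ is squarefree and has a zero in $U$. It then has infinitely many zeros in $U$, since $s\geq2$.

Points of $V$ with the same image under $\varphi_F$ give the same zero set in $U$. If $\dim Y_F<s$, then the fibers of $\varphi_F$ are infinite, and we get grids of every size. Hence $\dim Y_F=s$. Shrinking $V$ again, we can assume that $\varphi_F$ makes it an unramified covering of a smooth open set $Y^\circ\subset Y_F$.

Take general $x_1,\ldots,x_s\in U$, and apply Lemma \ref{lem:proper} to $Y_F$ and to $Y_F\setminus Y^\circ$. The hyperplanes $\Pi_{x_i}$ meet $Y_F$ in a finite subset of $Y^\circ$. By B\'ezout's theorem, the system
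\begin{equation}\label{eq:system}
F(x_1,y)=\cdots=F(x_s,y)=0
\end{equation}
has exactly $\deg\varphi_F\cdot\deg Y_F$ solutions $y\in V$, counted with multiplicity.

We claim that these solutions are simple. Let $W\subset U^s\times V$ be defined by \eqref{eq:system}, and let $W'\subset W$ be the set where $d_xF(x_i,y)=0$ for some $i$. As $F(\cdot,y)$ is squarefree, we have $\dim W'\leq s+s(s-1)-1<s^2$, so $W'$ misses the general fiber of $W\to U^s$. On $W\setminus W'$ the $s$ equations have independent differentials. By generic smoothness the general fiber is reduced, which proves the claim.

The solutions form a grid with $x_1,\ldots,x_s$, so $\deg\varphi_F\cdot\deg Y_F\leq t-1$. Finally, $Y_F$ is irreducible and spans $\PP^N$, which implies $\deg Y_F\geq N-s+1$ \cite[Lecture 18]{H2}. This gives $N+1\leq s+t-1$.
\end{proof}

\section{The three conjectures}
\label{sec:conj}

\subsection{Changes of coordinates}

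Let $L_F\subset\C[y]$ be the linear span of the polynomials $F(x,\cdot)$ for $x\in\C^s$. A birational map $\sigma$ amounts to a new system of generators $y'=(y_1',\ldots,y_s')$ of the field $\C(y)$. We say that \emph{$\sigma$ brings $F$ to degree $d$} if $Z(F)$ agrees, on a product of nonempty open sets, with the zero set of a polynomial $F'(x,y')$ of degree at most $d$ in $y'$.

\begin{lemma}\label{lem:span}
Let $F$ be squarefree in $\C(y)[x]$. If $\sigma$ brings $F$ to degree $d$, then there is a nonzero $r\in\C(y)$ such that $rL_F$ consists of polynomials in $y'$ of degree at most $d$.
\end{lemma}
\begin{proof}
Remove from $F'$ its repeated factors, and remove from $F$ and $F'$ their factors in $\C[x]$. This does not change $L_F$ or increase the degree of $F'$. The two polynomials now have the same irreducible factors in $\C(y)[x]$, so $F'=rF$ with $r\in\C(y)$.
\end{proof}

The next lemma hides a polynomial of high degree in the branch locus of a double cover.

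\begin{lemma}\label{lem:double}
Let $G(x,u)$ be squarefree in $\C(u)[x]$, with $1,u_1,\ldots,u_s\in L_G$, and let $Z(G)\subset\C^s\times\C^s$ be $(s,t)$-grid-free. Set
\[F_n(x,y)=G(x,y_1,\ldots,y_{s-1},y_s^2-y_1^n).\]
Then $Z(F_n)$ is $(s,2t-1)$-grid-free. If some $\sigma$ brings $F_n$ to degree $d$, then $n\leq2(d+1)^s$.
\end{lemma}
\begin{proof}
The first claim holds because the substitution $y\mapsto u$ is at most two-to-one.

The field $\C(y)$ is the quadratic extension of $\C(u)$ by a square root of $u_s+u_1^n$, so it is generated over $\C(u)$ by one of the new coordinates $y_j'$. By Lemma \ref{lem:span}, the $u_i$ are quotients of polynomials in $y'$ of degree at most $d$, with a common denominator. Hence the image of $y'\mapsto(u,y_j')$ is dense in an irreducible hypersurface of degree at most $(d+1)^s$. The equation of this hypersurface is quadratic in the last variable, and its discriminant $D\in\C[u]$ is nonzero and has degree at most $2(d+1)^s$. Since $D$ and $u_s+u_1^n$ define the same quadratic extension, their product is a square. The irreducible polynomial $u_s+u_1^n$ therefore divides $D$.
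\end{proof}

\subsection{General hypersurfaces}

We also need grid-free hypersurfaces with a prescribed second factor. Dimension counts of the following kind appear in \cite{BBK,B2}.

\begin{lemma}\label{lem:general}
Let $Z\subset\PP^r$ be irreducible of dimension $s$, and let $m=s^2$. There is a polynomial $G(x,z)$ on $\C^s\times\C^{r+1}$, homogeneous of degree $m$ in $z$, with the following properties. For any distinct $x_1,\ldots,x_s$, the forms $G(x_i,\cdot)$ have at most $m^s\deg Z$ common zeros on $Z$. The forms $G(x,\cdot)$ span all forms of degree $m$, and $G(\cdot,z)$ is squarefree for general $z\in Z$.
\end{lemma}
\begin{proof}
Take a general $G$ of large degree in $x$. The last two properties are then clear.

Call a tuple of forms $(G_1,\ldots,G_s)$ of degree $m$ \emph{bad} if it has infinitely many common zeros on $Z$. In a bad tuple, some $G_j$ vanishes on a positive-dimensional component of $Z\cap Z(G_1,\ldots,G_{j-1})$. Any $m+1$ points impose independent conditions on forms of degree $m$, so the bad tuples have codimension at least $m+1$. For fixed distinct $x_i$, the linear map $G\mapsto(G(x_i,\cdot))_i$ is surjective. The $x_i$ depend on only $s^2<m+1$ parameters, so a general $G$ never gives a bad tuple. B\'ezout's inequality completes the proof.
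\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
(a) We may assume that $t=s$, so that Theorem \ref{thm:structure} applies to both factors. If $s=2$, then $\varphi_F$ is a birational map to $Y_F=\PP^2$, and it brings $F$ to degree one.

Let $s=3$. If $\deg Y_F=1$, then $N=3$, and both $\varphi_F$ and $x\mapsto\Pi_x$ are dominant. The points of a general line and the planes containing it then give grids of every size. So $Y_F$ is a quadric in $\PP^4$ and $\deg\varphi_F=1$. Projection from a smooth point parametrizes $Y_F$ birationally by quadratic forms, which brings $F$ to degree two.

For $s\geq4$ no reduced $F$ is almost $(s,s)$-grid-free (compare \cite{BBK}). This is the case $k=\C$ of Proposition \ref{prop:main} below, whose proof does not use this section.

(b) Apply Lemma \ref{lem:double}. For $s=2$ take $G=x_1u_1+x_2-u_2$, which is $(2,2)$-grid-free. For other $s$, take the polynomial of Lemma \ref{lem:general} for $Z=\PP^s$, and set $z=(1,u)$. The resulting hypersurfaces are grid-free on all of $\C^s\times\C^s$, and each of the three conjectures would bring them to bounded degree.

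(c) For $n\geq2$ let
\[F=x_1y_1^{n+1}y_2^{n}+x_2y_1^{n}y_2^{n-1}-1.\]
On $Z(F)$ we have $y_1y_2\neq0$, and there the two monomials determine $y$, because their exponent matrix has determinant $-1$. Distinct $y$ thus give distinct lines in the $x$-plane, and $Z(F)$ is $(2,2)$-grid-free. Suppose that an isomorphism $\sigma$ from $\C^2$ to an open subset of $\PP^2$ brings $F$ to degree $d$. By Lemma \ref{lem:span}, the function $y_1^{n+1}y_2^n$ becomes a quotient of forms of degree at most $d$. It vanishes to order $n+1$ along the image of the line $y_1=0$, so $d>n$.

(d) Hassett, Pirutka, and Tschinkel \cite{HPT} constructed a smooth family of projective fourfolds over a connected curve, in which the rational fibers are dense but the very general fiber is not stably rational. Multiply the fibers by $\PP^{s-4}$. Over an open part of the curve, we get varieties $Z_b\subset\PP^r$ of dimension $s$ and of constant degree, such that infinitely many $Z_b$ are rational and the very general one is not.

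For each rational $Z_b$, choose a birational parametrization $\nu=(\nu_0:\cdots:\nu_r)$ by polynomials in $y$, and set $F=G(x,\nu(y))$ with $G$ from Lemma \ref{lem:general}. This is almost $(s,t)$-grid-free, with $t$ independent of $b$. The space $L_F$ contains all $\nu_j^{m-1}\nu_i$, so $\deg\varphi_F=1$. If $F$ can be brought to degree $d$, then Lemma \ref{lem:span} gives a birational parametrization of $Z_b$ by polynomials of degree at most $d$. For fixed $d$, the set of $b$ that admit such a parametrization is constructible. It omits the very general point of the curve, so it is finite. Hence no single $d$ works for all these $F$.
\end{proof}

\section{Rational grids}
\label{sec:rational}

In this section and the next, $k$ is a subfield of $\C$ that is \emph{pseudo algebraically closed}: every absolutely irreducible variety over $k$ has a Zariski dense set of $k$-points (see \cite{FJ}). Varieties need not be closed or irreducible. We use two consequences of this property.
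\begin{enumerate}
\item[(P1)] Suppose that exactly one irreducible component over $\C$ of a $k$-variety passes through a given $k$-point, as happens at a smooth point. Then that component is Galois invariant, so its $k$-points are dense.
\item[(P2)] A $k$-variety with a point over the Laurent series field $k((\tau))$ has a $k$-point. Indeed, $k$ is algebraically closed in $k((\tau))$, so the point is generic on an absolutely irreducible subvariety.
\end{enumerate}

\subsection{Correspondences}

A \emph{correspondence of order $s$} is an absolutely irreducible $k$-variety $H$ of dimension $2s-1$, with dominant maps to varieties $X$ and $Y$ of dimension at most $s$, such that $H\to X\times Y$ is generically finite. A \emph{rational grid} is a grid in the image of $H(k)$. We may replace $H$ by a dense open subset when we look for one, and by (P2) it is enough to find a grid over $k((\tau))$.

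Suppose that $H,X,Y$ are smooth, that $H\to X\times Y$ is an immersion, and that $H\to X$ and $H\to Y$ are submersions. If $\dim X=\dim Y=s$, then a small neighborhood of any $h\in H$ maps onto a germ $F(x,y)=0$ with $d_xF\neq0$ and $d_yF\neq0$. For $h\in H(k)$, we choose $F$ to have Taylor coefficients in $k$, in local coordinates defined over $k$. The two dual families give two \emph{Gauss maps}
\[\alpha(h)=(x,[d_xF])\in\PP(T^*X),\qquad \beta(h)=(y,[d_yF])\in\PP(T^*Y).\]
Set $T_1=\ker d_xF$ and $T_2=\ker d_yF$. The mixed second derivatives of $F$ define a bilinear form on $T_1\times T_2$, which we call the \emph{mixed Hessian}. Its two kernels are $\ker d\beta\subset T_1$ and $\ker d\alpha\subset T_2$. We call $H$ \emph{nondegenerate} if all the assumptions of this paragraph hold and the mixed Hessian is nonsingular everywhere. Then $\alpha$ and $\beta$ are local isomorphisms.

The next lemma is a local analogue of the dichotomy in \cite{MPVZ}: a degenerate correspondence is Cartesian.

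\begin{lemma}\label{lem:cartesian}
A correspondence either has a nondegenerate dense open subset, or has rational grids of every size.
\end{lemma}
\begin{proof}
By generic smoothness we can assume that the varieties are smooth and that the maps are an immersion and two submersions. Suppose that, near some $h\in H(k)$, the image of $H$ contains a product $A\times B$ of smooth positive-dimensional germs defined over $k$. Then the $k[[\tau]]$-points of $A$ and $B$ give grids of every size. This happens if $\dim X+\dim Y=2s-1$, so we assume that $\dim X=\dim Y=s$.

Shrink $H$ so that the mixed Hessian has constant corank $c$, and suppose that $c>0$. Consider the one-form $\theta=d_xF$ on $H$. Its kernel is $T_1\oplus T_2$, and on this kernel $d\theta$ is the alternating form given by the mixed Hessian. Its radical $K=\ker d\beta\oplus\ker d\alpha$ is the Cauchy characteristic distribution of $\theta$, and it is integrable. Indeed, for a vector field $v$ in $K$, the Lie derivative $\mathcal L_v\theta=\iota_vd\theta$ is a multiple of $\theta$, so the flow of $v$ preserves $K$.

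The leaf of $K$ through a point $h\in H(k)$ has dimension $2c$, and its projections to $X$ and $Y$ have constant rank $c$. It is therefore locally the product $A\times B$ of its two images. The germs $A$ and $B$ are the fibers of $\beta$ and $\alpha$ through $h$, so they are defined over $k$.
\end{proof}

\subsection{Splitting a multiple point}

We now show that a single rational solution of multiplicity $\mu$ can be exchanged for $\mu$ distinct rational solutions. The use of transpositions follows Harris \cite{H1}.

\begin{lemma}\label{lem:split}
Let $H$ be nondegenerate of order $s$. Let $h_1,\ldots,h_s\in H(k)$ lie over $(x_1,y_0),\ldots,(x_s,y_0)$, with local equations $F_i$. If $y_0$ is an isolated solution of multiplicity $\mu$ of the system $F_i(x_i,y)=0$, then $H$ has a rational $(s,\mu)$-grid.
\end{lemma}
\begin{proof}
Let $W$ be the $s$-fold fiber product of $H$ over $Y$, which is smooth of dimension $s^2$. Let $w=(h_1,\ldots,h_s)$, and let $\pi:W\to X^s$ be the projection. A small connected neighborhood $\Omega$ of $w$ is a branched covering of degree $\mu$ of a ball. We claim that its monodromy group is $S_\mu$.

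Write $\xi_i=d_yF_i$. Since $\beta$ is a local isomorphism, $(y,[\xi_1],\ldots,[\xi_s])$ are local coordinates on $W$. Up to a unit, the Jacobian of $\pi$ is $\det(\xi_1,\ldots,\xi_s)$, which has no repeated factor in these coordinates. Over a general point of the branch divisor, a finite map has the form $(z_1^e,z_2,\ldots)$ at each ramification point, so here $e=2$.

At such a ramification point the $\xi_i$ satisfy a single relation $\sum c_i\xi_i=0$, and all $c_i$ are nonzero, since this fails only in codimension two. The image of $d\pi$ is the tangent hyperplane of the branch divisor, and it is given by
\[\sum_i c_i\,d_xF_i(\dot x_i)=0.\]
So the branch point determines $[d_xF_1]$. The dual Gauss map $\alpha$ is injective near $h_1$, so the branch point also determines $y$. Hence there is just one ramification point above it, and a small loop around the branch divisor acts as a transposition. These loops generate the monodromy group, because the ball is simply connected. The group is transitive, because $\Omega$ is a connected manifold. A transitive group generated by transpositions is $S_\mu$, as claimed.

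Let $W^{(\mu)}\subset W^\mu$ be the $k$-variety of tuples of unramified points that lie in one fiber of $\pi$ and have distinct images in $Y$. It is smooth, and by the claim $W^{(\mu)}\cap\Omega^\mu$ is connected. Thus exactly one component of its closure contains $(w,\ldots,w)$. By (P1), this component has a dense set of $k$-points. It dominates $X^s$, so a general one of these points gives an $(s,\mu)$-grid.
\end{proof}

\section{Hypersurfaces over finite fields}
\label{sec:finite}

The main case of Theorem \ref{thm:finite} is $s=4$. We will intersect two sections to get a surface, and choose two more sections that are tangent to this surface at the same point. Usually that point has multiplicity at least four, or lies on a common curve defined over $k$. The remaining possibility is a common curve with two conjugate branches, and the following lemma deals with it.

\begin{lemma}\label{lem:circle}
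For $i=3,4$, let $F_i\in k[[a_0,a_1,a_2,u,v]]$ satisfy
\[F_i\equiv a_0+a_1u+a_2v\pmod{(u,v)^2}.\]
Suppose that the quadratic part of $F_3(0;u,v)$ has no nontrivial zero over $k$. Then there are $a^{(3)},a^{(4)}\in(\tau k[[\tau]])^3$ such that $F_3(a^{(3)};u,v)$ and $F_4(a^{(4)};u,v)$ have at least four common zeros in $(\tau k[[\tau]])^2$.
\end{lemma}
\begin{proof}
Let $Q_i$ be the quadratic part of $F_i(0;u,v)$. For $b\in k[[\tau]]^3$, define
\[G_i(b)=\tau^{-2}F_i(\tau^2b_0,\tau b_1,\tau b_2;\tau u,\tau v)\in k[u,v][[\tau]].\]
Modulo $\tau$ this equals $b_0+b_1u+b_2v+Q_i$. Moreover, for any $m\geq0$, a change of $b$ by an element of $\tau^mk^3$ adds $\tau^m\ell$ to $G_i(b)$ modulo $\tau^{m+1}$, where the affine function $\ell(u,v)$ can be chosen freely.

Fix $G_3=G_3(-1,0,0)$. Its reduction defines the smooth conic $C$ with equation $Q_3=1$. Starting with $m=0$, suppose that we have found $b$ with
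\[G_4(b)\equiv\tau^m g\pmod{G_3},\]
and let $g_0\in k[u,v]$ be the reduction of $g$. If $g_0$ agrees on $C$ with an affine function, then we change $b$ so as to cancel it, and increase $m$. If this goes on forever, then $b$ converges, and the limit $G_4(b)$ vanishes at every zero of $G_3$ in $k[[\tau]]^2$. By Hensel's lemma there are infinitely many such zeros, and we are done.

Otherwise we reach a function $g_0$ that is not affine on $C$. The two points of $C$ at infinity are conjugate over $k$, so $g_0$ has poles of the same order $e$ at both. A regular function on $C$ with at most simple poles there is affine, so $e\geq2$. The graph of $g_0$ over $C$ is thus an absolutely irreducible space curve of degree $2e\geq4$. By the uniform position theorem \cite[Section III.1]{ACGH}, its general plane section has the full symmetric group as monodromy group. The variety of transversal planes with four marked points of intersection is therefore absolutely irreducible, and its $k$-points are dense.

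This gives an affine function $\ell$ such that $g_0+\ell$ has four simple zeros in $C(k)$. Change $b$ so that $g_0$ becomes $g_0+\ell$. By Hensel's lemma the four zeros lift to common zeros of $G_3$ and $g$, and hence of $G_3$ and $G_4(b)$.
\end{proof}

\begin{proposition}\label{prop:main}
Every correspondence of order $s\geq4$ has a rational $(s,s)$-grid.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:cartesian}, we can assume that $H$ is nondegenerate. First let $s=4$.

Take $h_1\in H(k)$. Applying (P1) to its fiber over $Y$, we find $h_2\in H(k)$ in that fiber such that $\beta(h_1)\neq\beta(h_2)$ and the images $x_1,x_2\in X$ are distinct. Let $\Sigma$ be the variety of pairs of points of $H$ that lie over $(x_1,y)$ and $(x_2,y)$ for some $y$ and have different images under $\beta$. It is a smooth surface immersed in $Y$, which is locally the transversal intersection of the two sections.

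Let $T$ consist of the pairs $(\sigma,h)\in\Sigma\times_YH$ for which $\beta(h)$ annihilates the tangent plane of $\Sigma$ at $\sigma$. Since $\beta$ is a local isomorphism, $T$ is a smooth threefold, and the fibers of $T\to\Sigma$ are smooth curves that are immersed in $X$. We replace $T$ by its component through the $k$-point $((h_1,h_2),h_1)$. We then pass to the dense open subset on which the projection $\rho:T\to X$ has maximal rank and avoids $x_1$ and $x_2$. Using (P1) twice, we find $k$-points $(\sigma,h_3)$ and $(\sigma,h_4)$ of $T$ with distinct images $x_3,x_4\in X$.

For $i=3,4$, restrict the local equation $F_i$ at $h_i$ to $X\times\Sigma$, and set $f_i=F_i(x_i,\cdot)$. Both $f_i$ vanish to order at least two at $\sigma$. Because $d_xF_i\neq0$ and the mixed Hessian is nonsingular, the map
\begin{equation}\label{eq:jet}
x\mapsto\big(F_i(x,\sigma),\,d_\Sigma F_i(x,\sigma)\big)\in\C^3
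\end{equation}
is a submersion at $x_i$. Locally $T$ is defined by $F_i=0$ and $d_\Sigma F_i=0$. So the fiber of $\rho$ through $(\sigma,h_i)$ is the germ $\{f_i=0,\ df_i=0\}$, and $\ker d\rho$ is the kernel of the Hessian of $f_i$. As $\rho$ has constant rank, this germ is smooth, and its dimension $c$ is the corank of the Hessian, for both values of $i$. If $c=2$, then $f_3=f_4=0$. If $c=1$, then $f_i$ is a unit times the square of the equation of a smooth curve. If $c=0$, then $f_i=0$ is an ordinary node.

Let $B$ be the germ $f_3=f_4=0$, with its reduced structure. If $B$ is a point, then the intersection multiplicity is at least $2\cdot2=4$, and Lemma \ref{lem:split} gives a rational $(4,4)$-grid. If $B$ contains a smooth positive-dimensional germ defined over $k$, then four $k[[\tau]]$-points of that germ form a grid with $x_1,\ldots,x_4$. By the list above, the only other possibility is that $B$ is the whole node $f_3=0$, and that its two tangent lines are conjugate over $k$. In that case we restrict $x$ to a three-dimensional germ through $x_i$, defined over $k$, on which \eqref{eq:jet} gives coordinates $a_0,a_1,a_2$. Lemma \ref{lem:circle} then moves $x_3$ and $x_4$ so that they have four common neighbors on $\Sigma$. Together with $x_1$ and $x_2$, this is a $(4,4)$-grid over $k((\tau))$.

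For $s>4$ we use induction. Take $h\in H(k)$ over $(x_0,y_0)$, with local equation $F$. Let $L\subset H^3$ be the variety of triples that lie over $(x,y_0)$, $(x_0,y)$, and $(x,y)$ for some $x$ and $y$. Near $(h,h,h)$, it is the hypersurface $F=0$ in the product of the smooth germs $F(\cdot,y_0)=0$ and $F(x_0,\cdot)=0$, which have dimension $s-1$. On this product the Taylor series of $F$ begins with the mixed Hessian, which is an irreducible quadratic form. So exactly one component of $L$ passes through $(h,h,h)$, and it is defined over $k$. After we remove the loci $x=x_0$ and $y=y_0$, it is a correspondence of order $s-1$. Adding $x_0$ and $y_0$ to one of its rational $(s-1,s-1)$-grids gives a rational $(s,s)$-grid of $H$.
\end{proof}

It remains to pass from $k$ to finite fields.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Suppose that there is a counterexample for every $C\in\mathbb N$. Along a subsequence the defining formulas are the same, apart from their parameters. Let $k$ be a nonprincipal ultraproduct of these fields, and let $P,Q,E$ now denote the resulting definable sets over $k$. The set $E$ is $(s,s)$-grid-free. The field $k$ has characteristic zero and the cardinality of the continuum, so it embeds in $\C$, and it is pseudo algebraically closed by the Lang-Weil bound \cite{LW}.

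We use two results of Chatzidakis, van den Dries, and Macintyre \cite{CDM}. First, if the Zariski closure of a nonempty definable set over $k$ has dimension $e$, then along the ultrafilter the corresponding finite sets have size $\Theta(q^e)$. So $P$ and $Q$ have dimension at most $s$, and $E$ has dimension at least $2s-1$. Second, every definable set over $k$ is the projection of the set of $k$-points of a variety. Let $V$ be such a variety for $E$.

The components of the Zariski closure of $V(k)$ are absolutely irreducible, and one of them has a projection of dimension at least $2s-1$. By Bertini's theorem, a general linear section of this component is an absolutely irreducible $k$-variety $H$ of dimension $2s-1$ on which the projection is generically finite. Since $H(k)$ is dense in $H$ and maps into $E\subset P\times Q$, this is a correspondence of order $s$. By Proposition \ref{prop:main}, $E$ contains an $(s,s)$-grid, which is a contradiction.
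\end{proof}

\section{Grids in projective norm graphs}
\label{sec:norm}

The \emph{projective norm graph} $\mathrm{NG}(q,s)$ has vertex set $\F_{q^{s-1}}\times\F_q^*$, and $(A,a)$ is adjacent to $(B,b)$ if the norm of $A+B$ over $\F_q$ equals $ab$. Alon, R\'onyai, and Szab\'o \cite{ARS} proved that it has no $K_{s,(s-1)!+1}$. If it avoided a smaller $K_{s,t}$, that could give new cases in which the K\H{o}v\'ari-S\'os-Tur\'an bound is tight. Bayer, M\'esz\'aros, R\'onyai, and Szab\'o \cite{BMRS} asked for the largest $t$ such that $\mathrm{NG}(q,s)$ contains $K_{s,t}$ for all large $q$, the known bounds being $s-1\leq t\leq(s-1)!$. Extending work of Grosu \cite{G}, they found $K_{4,6}$ in $\mathrm{NG}(q,4)$ for $q$ coprime to six. We know of no corresponding result for $s\geq5$.

\begin{theorem}\label{thm:norm}
For every $s\geq3$ and every sufficiently large prime power $q$, the graph $\mathrm{NG}(q,s)$ contains $K_{s,(s-1)!}$.
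\end{theorem}

As in Lemma \ref{lem:split}, we show that a monodromy group is symmetric. To cover every characteristic, we produce the transposition explicitly, and we get double transitivity from the dual family.

\begin{proof}
Set $m=s-1$. Over $\overline{\F}_q$, a linear change of coordinates turns the norm into a product. The common neighbors $y=(B,b)$ of the vertices $x_j=(A_j,a_j)$ are then the solutions with $b\neq0$ of
\begin{equation}\label{eq:norm}
\prod_{i=1}^m(A_{ji}+B_i)=a_jb\qquad(j=1,\ldots,s).
\end{equation}
For now we allow $a_j=0$. Solving for the $a_j$ shows that the variety $W$ of all solutions $(x_1,\ldots,x_s,y)$ is open in an affine space of dimension $s^2$. Let $\pi$ be its projection to $(x_1,\ldots,x_s)$. The equations \eqref{eq:norm} are hyperplane sections of the cone over the Segre variety $(\PP^1)^m$, which has degree $m!$. So a fiber of $\pi$ has at most $m!$ isolated points, counted with multiplicity.

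We first construct a fiber with one double point and $m!-2$ simple points. Take general $A_{ji}$, and $a_4=\cdots=a_s=0$. The equations with $j\geq4$ force $B_{\iota(j)}=-A_{j\iota(j)}$ for one of the $m!/2$ injections $\iota:\{4,\ldots,s\}\to\{1,\ldots,m\}$. Write $B',B''$ for the two remaining coordinates of $B$, and $A_j',A_j''$ for the matching coordinates of $A_j$. The first three equations determine $b$, and say that $(a_1:a_2:a_3)$ is the image of $(B',B'')$ under the map $\rho_\iota$ with coordinates
\[(A_j'+B')(A_j''+B'')\prod_{r\geq4}(A_{j\iota(r)}-A_{r\iota(r)})\qquad(j=1,2,3).\]
This is a finite morphism $\PP^1\times\PP^1\to\PP^2$ of degree two. Its affine critical points are the zeros of the determinant with rows
\[\big(A_j'+B',\ A_j''+B'',\ (A_j'+B')(A_j''+B'')\big).\]
Column operations show that this determinant is a nonzero polynomial of bidegree $(1,1)$. It vanishes at the three points $(-A_j',-A_j'')$, so it is irreducible. Let $\Delta_\iota\subset\PP^2$ be the closure of the image of its zero set. This is an irreducible curve that is not a coordinate line. Let $\Gamma_\iota$ be the union of $\Delta_\iota$ with the images of the lines $B'=\infty$, $B''=\infty$, $B'=-A_r'$, and $B''=-A_r''$, for $r\geq4$.

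Over a point outside $\Gamma_\iota$, the injection $\iota$ contributes two simple solutions of \eqref{eq:norm}. Over a general point of $\Delta_\iota$ it contributes one double solution. In both cases these solutions belong to no other injection. So it suffices to show that $\Delta_\iota\not\subset\Gamma_{\iota'}$ for $\iota'\neq\iota$.

Choose $r$ with $i=\iota'(r)\neq\iota(r)$, and vary $z=A_{ri}$. This leaves $\Delta_\iota$ unchanged, while $\Gamma_{\iota'}$ is the image of a fixed curve under the diagonal map with entries $A_{1i}-z$, $A_{2i}-z$, $A_{3i}-z$. If the inclusion held for general $z$, then $\Delta_\iota$ would be invariant under the quotients of infinitely many of these maps. No nontrivial Laurent monomial in the three entries is constant in $z$, so those quotients generate a dense subgroup of the torus acting on $\PP^2$. But the only irreducible curves invariant under that torus are the coordinate lines. This gives the required fiber.

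It follows that $\pi$ is separable of degree $m!$. Since $W$ is smooth, its completed local ring at the double point is a domain, of rank two over the completed local ring of the base. So the Galois group of $\pi$ contains a transposition.

Next we fix two distinct points $y=(B,b)$ and $\tilde y=(\tilde B,\tilde b)$, and use duality. Their common neighbors $x$ are parametrized by the solutions $A$ of
\[\tilde b\prod_i(A_i+B_i)=b\prod_i(A_i+\tilde B_i).\]
This equation is never trivial, so its solution set has dimension at most $s-2$. For general $y$ and $\tilde y$ it is irreducible, being linear in $A_1$ with coprime coefficients. Hence the part of the fiber square of $\pi$ where $y\neq\tilde y$ has exactly one component of dimension $2s+s(s-2)=s^2$. The Galois group is therefore doubly transitive, and as it contains a transposition it is $S_{m!}$.

Now consider the variety of tuples $(x_1,\ldots,x_s)$ together with an ordered list of $m!$ distinct simple solutions. We have shown that it is absolutely irreducible. The same holds for its dense open subset on which all $a_j$ are nonzero and all $s+m!$ vertices are distinct. In the original coordinates, this subset is defined over $\F_q$ by $O_s(1)$ equations and inequations of degree $O_s(1)$. By the Lang-Weil bound \cite{LW} it has an $\F_q$-point when $q$ is large, and such a point is a copy of $K_{s,m!}$.
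\end{proof}

\section{Discussion}
\label{sec:discussion}

\paragraph{Small characteristic.}
Theorem \ref{thm:finite} says nothing about fields $\F_{p^n}$ with $p$ fixed. Its proof relies on generic smoothness, on the integration of a distribution, and on the uniform position theorem, and each of these can fail in positive characteristic.

\begin{question}
Does Theorem \ref{thm:finite} hold for all sufficiently large $q$?
\end{question}

\paragraph{Higher codimension.}
An algebraic graph could also reach the K\H{o}v\'ari-S\'os-Tur\'an bound with $q^{rs}$ vertices and an edge set of codimension $r\geq2$. Theorem \ref{thm:finite} covers this when the graph comes from a hypersurface over $\F_{q^r}$, but not in general. The mixed Hessian is then vector-valued, and the Gauss maps are no longer local isomorphisms.

\begin{question}
Are there $K_{4,4}$-free graphs of bounded complexity over $\F_q$ with $O(q^{4r})$ vertices and $\Omega(q^{7r})$ edges, for some $r\geq2$?
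\end{question}

\paragraph{About the birational conjecture.}
For $s=2$, Theorem \ref{thm:conj} decides all three conjectures for every $t\geq2$. For larger $s$ we have not tried to find the smallest $t$ at which they fail. Our counterexamples with $\deg\varphi_F=1$ need $s\geq4$, because they come from the behavior of rationality in families, and we do not know if there are any for $s=3$.

\end{document}
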